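\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[plain]{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{proofclaim}{\par\noindent{\it Proof of claim}. }{\hfill$\lozenge$\par\addvspace{6pt plus 6pt}}

\newcommand{\cho}{\chi_{\ell}}
\newcommand{\dic}{\vec{\chi}}
\newcommand{\dicho}{\dic_{\ell}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
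\let\leq\leqslant
\let\geq\geqslant

\title{Polynomial bounds for the list version\\ of a conjecture of Erd\H{o}s and Neumann-Lara}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{list dichromatic number} of a digraph is the least $t$ such that, from any lists of $t$ colours, its vertices can be coloured without a monochromatic directed cycle. Harutyunyan, Picasarri-Arrieta, and Puig i Surroca showed that a graph with list chromatic number $k$ has an orientation with list dichromatic number $\Omega(\ln k)$. They left open the true order, noting that it might be as large as $k/\ln k$. We prove that it is polynomial but far from linear: some orientation always reaches $\Omega(k^{1/3}/\ln k)$, while there are graphs none of whose orientations exceeds $\sqrt k$. For graphs of bounded fractional chromatic number, in particular for bipartite graphs, we show that $\sqrt k$ is the right answer up to a logarithmic factor. Our method also shows that, for fixed $d$, the $d$-improper choosability is $\Omega(\sqrt k/\ln k)$, an exponential improvement on a bound of Kang.

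\medskip
\noindent{\bf Keywords:} list chromatic number, list dichromatic number, improper choosability, Erd\H{o}s--Neumann-Lara conjecture.
\end{abstract}

\section{Introduction}

A colouring of the vertices of a digraph $D$ is a \emph{dicolouring} if no directed cycle is monochromatic. The least number of colours in a dicolouring is the \emph{dichromatic number} $\dic(D)$~\cite{erdos,neumannlara}. For a graph $G$, we write $\dic(G)$ for the largest dichromatic number of an orientation of $G$. Erd\H{o}s and Neumann-Lara asked whether this parameter can stay bounded while the chromatic number grows.

\begin{conjecture}[\cite{erdos}]\label{conj:ENL}
There is a function $f$ such that every graph $G$ with $\chi(G)\geq f(k)$ satisfies $\dic(G)\geq k$.
\end{conjecture}

The conjecture is open, but its fractional relaxation is well understood. Recall that the \emph{fractional chromatic number} $\chi_f(G)$ is the least $r$ for which some non-empty finite multiset of independent sets has every vertex in at least a $1/r$ fraction of its members. Mohar and Wu~\cite{moharwu} proved a lower bound on the fractional analogue of $\dic(G)$, which gives
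\begin{equation}\label{eq:MW}
\dic(G)\geq \frac{\chi_f(G)}{4\log_2\big(2\mathrm e\,\chi_f(G)^2\big)}.
\end{equation}
Complete graphs show that this is tight up to a constant factor.

This paper concerns the list version. A \emph{$k$-list assignment} $L$ gives each vertex $v$ a set $L(v)$ of at least $k$ colours, and an \emph{$L$-colouring} picks the colour of each $v$ from $L(v)$. The \emph{choosability} $\cho(G)$ is the least $k$ such that every $k$-list assignment admits a proper $L$-colouring~\cite{ERT,vizing}. Asking for a dicolouring instead defines the \emph{dichoosability} $\dicho(D)$~\cite{BHL}, and $\dicho(G)$ is its maximum over the orientations $D$ of $G$. Harutyunyan, Picasarri-Arrieta, and Puig i Surroca recently established the list analogue of Conjecture~\ref{conj:ENL}.

\begin{theorem}[\cite{HPP}]\label{thm:HPP}
Every graph $G$ satisfies $\dicho(G)\geq(\frac13-o(1))\log_2\cho(G)$.
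\end{theorem}

Their proof extends a theorem of Alon~\cite{alon} by showing that minimum degree $d$ forces $\dicho(G)=\Omega(\ln d)$. Since $\dicho(K_{n,n})=\Theta(\ln n)$~\cite{BHL}, no argument that uses only the minimum degree can give more than a logarithm. They left open the optimal dependence, and remarked that even $\dicho(G)=\Omega(\cho(G)/\ln\cho(G))$, in line with~\eqref{eq:MW}, was not excluded. We show that the dependence is polynomial.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that, for every integer $t\geq2$, every graph $G$ with $\dicho(G)\leq t$ satisfies
\[
\cho(G)\leq C\,\chi_f(G)\,t^2\ln^2t.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Every graph $G$ with at least one edge satisfies
$\displaystyle\dicho(G)=\Omega\left(\frac{\cho(G)^{1/3}}{\ln\cho(G)}\right)$.
\end{corollary}
\begin{proof}
Let $t=\max(\dicho(G),2)$. As $\dic(G)\leq t$, inequality~\eqref{eq:MW} gives $\chi_f(G)=O(t\ln t)$. Hence $\cho(G)=O(t^3\ln^3t)$ by Theorem~\ref{thm:main}, and it remains to note that $t\leq\cho(G)$.
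\end{proof}

If $\chi_f(G)$ is bounded, Theorem~\ref{thm:main} gives the stronger bound $\dicho(G)=\Omega(\sqrt{\cho(G)}/\ln\cho(G))$. The next example shows that this is best possible up to the logarithm. In particular, the near-linear bound mentioned above is false.

\begin{theorem}\label{thm:example}
For every integer $t\geq2$, there is a bipartite graph $G$ with $\cho(G)=t^2$ and $\dicho(G)\leq t$.
\end{theorem}
\begin{proof}
Let $m=t^2-1$, and let $G$ be the complete bipartite graph with sides $X$ and $Y$ of sizes $m$ and $m^m$. It is classical that $\cho(G)=m+1$. Indeed, $G$ is $m$-degenerate, and it cannot be properly coloured if $X$ receives disjoint lists of size $m$ and $Y$ receives all their transversals.

Now take any lists of size $t$. As long as some colour appears in the lists of at least $t$ uncoloured vertices of $X$, give it to all of them. At most $t-1$ colours are used in this way; call them \emph{popular}. The remaining vertices of $X$ have no popular colour in their lists, and each colour appears in fewer than $t$ of these lists. By Hall's theorem, they can be given pairwise distinct colours. Finally, give each vertex of $Y$ a colour that is not popular. Every colour class either lies in $X$ or has at most one vertex in $X$. It thus induces a forest, which is acyclic in every orientation.
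\end{proof}

Hence the best function $f$ in the list version of Conjecture~\ref{conj:ENL} satisfies $(k-1)^2<f(k)=O(k^3\ln^3k)$ for $k\geq3$. We have not been able to close the gap between the exponents $2$ and $3$ for general graphs, and we expect the former to be correct.

As observed in~\cite{HPP}, there is an older question of the same kind. A colouring is \emph{$d$-improper} if each colour class induces a graph of maximum degree at most $d$, and we denote the corresponding list parameter by $\cho^d(G)$. Kang~\cite{kang} proved that $\cho^d(G)=\Omega(\ln\cho(G))$ for fixed $d$, and asked for the best such bound, a problem that he traces back to 2004. Here too we obtain a polynomial bound, although we do not decide whether a linear one holds.

\begin{theorem}\label{thm:improper}
For every fixed $d\geq1$, every graph $G$ with at least one edge satisfies
\[
\cho^d(G)=\Omega\left(\frac{\sqrt{\cho(G)}}{\ln\cho(G)}\right).
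\]
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:improper} both rely on a rounding result for graphs of bounded degree, which we prove in full. An \emph{$L$-multicolouring} gives each vertex $v$ a set $S(v)\subseteq L(v)$, so that adjacent vertices get disjoint sets. It is \emph{$s$-fold} if $|S(v)|\geq s$ for all $v$.

\begin{theorem}\label{thm:round}
There is a constant $C_0$ such that the following holds for all $\Delta\geq3$ and $r\geq1$. Let $G$ be a graph with maximum degree at most $\Delta$ and $\chi_f(G)\leq r$, and let $K\geq C_0\,r\ln^2\Delta$. Then, for every $K$-list assignment $L$, the graph $G$ has a $\frac{K}{4r}$-fold $L$-multicolouring.
\end{theorem}

For bipartite graphs this gives choosability $O(\ln^2\Delta)$, to be compared with the bound of order $\Delta/\ln\Delta$ in~\cite{BMS}. The exponent of the logarithm cannot be lowered. Disproving a conjecture of Alon and Krivelevich~\cite{AK}, Yu and Yu~\cite{yuyu} recently found bipartite graphs with choosability $\Omega(\ln^2\Delta/(\ln\ln\Delta)^3)$.

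\section{Preliminaries}

To prove Theorem~\ref{thm:main}, we first show that a graph with $\dicho(G)\leq t$ has no very unbalanced bipartite subgraph in which the vertices of the large side have degree $8t^2$. This is a variant of the two-stage random list assignment of Alon~\cite{alon}, as developed in~\cite{HPP,kang}, but here the degree is polynomial in $t$ and only the imbalance is exponential. We deduce that $G$ is the union of an $O(t^2)$-degenerate graph and a graph of maximum degree $t^{O(t)}$. Theorem~\ref{thm:round} handles the second graph, and leaves enough colours at each vertex to handle the first one greedily.

Theorem~\ref{thm:round} is reduced to bipartite graphs by repeated halving, as in the work of Lov\'asz, Spencer, and Vesztergombi~\cite{LSV} on discrepancy. In the bipartite case we attach a real number to each colour of each list, and minimise the largest eigenvalue of a matrix that records conflicts and imbalances. If the minimum were large, a random perturbation obeying a few linear constraints would decrease it. The idea of finding such a perturbation by counting dimensions also comes from discrepancy theory~\cite{BDG,beckfiala}.

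We use the following known results.

\begin{lemma}[{\sc Chernoff}]\label{lem:chernoff}
A binomial random variable $X$ with mean $\mu$ satisfies $\PP(X\leq(1-\epsilon)\mu)\leq\exp(-\epsilon^2\mu/2)$ for all $0<\epsilon<1$.
\end{lemma}

\begin{lemma}[\cite{manber}]\label{lem:acyclic}
A graph with $n$ vertices and average degree at most $\Gamma$ has at most $(\Gamma+1)^n$ acyclic orientations.
\end{lemma}

\begin{lemma}[\cite{haxell}]\label{lem:haxell}
If the vertex set of a graph of maximum degree at most $d\geq 1$ is partitioned into parts of size at least $2d$, then some independent set meets every part.
\end{lemma}

\begin{lemma}[see {\cite[Chapter~II]{kato}}]\label{lem:perturb}
Let $W(s)$ be a smooth family of real symmetric matrices. Suppose that $W(0)$ has eigenvalues $\lambda_1>\lambda_2\geq\dots\geq\lambda_n$, with orthonormal eigenvectors $\psi_1,\dots,\psi_n$. Then the largest eigenvalue $\lambda(s)$ of $W(s)$ is smooth near $0$, and
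\[
\lambda'(0)=\psi_1\tp W'(0)\psi_1,\qquad
\lambda''(0)=\psi_1\tp W''(0)\psi_1+2\sum_{i\geq2}\frac{(\psi_i\tp W'(0)\psi_1)^2}{\lambda_1-\lambda_i}.
\]
\end{lemma}

We also need a smooth measure of how far the coordinates of a vector are from being normally distributed. Let $\Phi$ be the standard normal distribution function. Given an integer $K\geq2$ and $0<\eta\leq1$, define, for $y\in\RR^K$,
\[
F_y(s)=\frac1K\sum_{i=1}^K\Phi\Big(\frac{s-y_i}{\eta}\Big)
\qquad\text{and}\qquad
P(y)=\int_{\RR}\big(F_y(s)-\Phi(s)\big)^2\,ds.
\]
The function $P$ is smooth. Item~(iv) below comes from the Ornstein--Uhlenbeck identity $\Phi''(s)+s\Phi'(s)=0$, familiar from Stein's method.

\begin{proposition}\label{prop:P}
We have $P(0)\leq\frac12$, and $P(y)\to\infty$ as $\|y\|\to\infty$. Moreover, for every $y\in\RR^K$:
\begin{enumerate}[label=(\roman*)]
\item $|\partial_iP(y)|\leq2/K$ for all $i$;
\item if $y_i>2\sqrt{\ln K}$, then $\partial_iP(y)>0$;
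\item all eigenvalues of the Hessian $\nabla^2P(y)$ are at least $-2/(K\eta)$;
\item $P(y)\leq\langle y,\nabla P(y)\rangle-(1-\eta^2)\tr\nabla^2P(y)+1/(K\eta)$;
\item at most $\big(\frac12+3\sqrt\eta+2P(y)^{1/3}\big)K$ indices $i$ satisfy $y_i\leq2\eta$.
\end{enumerate}
\end{proposition}
\begin{proof}
As $\Phi(s/\eta)$ lies between $\Phi(s)$ and $\mathbf 1_{s\geq0}$, we have $P(0)\leq\frac12\int|\mathbf 1_{s\geq0}-\Phi(s)|\,ds\leq\frac12$. For $s\leq y_i$ we have $F_y(s)\leq1-\frac1{2K}$, while $\Phi(s)\to1$ as $s\to\infty$. So $P(y)\to\infty$ as $\max_iy_i\to\infty$, and symmetrically as $\min_iy_i\to-\infty$.

Write $F=F_y$ and $e=F-\Phi$, so that $|e|\leq1$. Let $g_i$ be the normal density with mean $y_i$ and variance $\eta^2$. Then
\begin{equation}\label{eq:derivs}
\partial_iP=-\frac2K\int e\,g_i,\qquad
\partial_i\partial_jP=\frac2{K^2}\int g_ig_j+\mathbf 1_{i=j}\,\frac2K\int e\,g_i'.
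\end{equation}
This gives (i). It also gives (iii), since the Gram matrix $(\int g_ig_j)_{i,j}$ is positive semidefinite and $\int|g_i'|\leq1/\eta$. If $y_i>2\sqrt{\ln K}$, then
\[
\int\Phi\,g_i=\Phi\Big(\frac{y_i}{\sqrt{1+\eta^2}}\Big)\geq1-\tfrac12\exp(-y_i^2/4)>1-\frac1{2K}
\geq\frac1K\sum_j\Phi\Big(\frac{y_i-y_j}{\sqrt2\,\eta}\Big)=\int Fg_i,
\]
which proves (ii).

For (iv), note that $F'=\frac1K\sum_ig_i$, that $\int g_i^2\leq\frac1{2\eta}$, and that $y_ig_i(s)=sg_i(s)+\eta^2g_i'(s)$. By~\eqref{eq:derivs},
\[
\tr\nabla^2P\leq\frac1{K\eta}+2\int e\,F''
\qquad\text{and}\qquad
\langle y,\nabla P\rangle=-2\int e\,(sF'+\eta^2F'').
\]
Since $F''+sF'=e''+se'$, integration by parts yields
\[
(1-\eta^2)\tr\nabla^2P-\langle y,\nabla P\rangle\leq\frac1{K\eta}+2\int e\,(e''+se')=\frac1{K\eta}-2\int(e')^2-P.
\]

For (v), let $p$ be the proportion of indices with $y_i\leq2\eta$, and let $s_0=2\eta+\sqrt\eta$. By Chebyshev's inequality, $F(s_0)\geq p\,\Phi(1/\sqrt\eta)\geq p-\eta$. If $e_0=e(s_0)$ is positive, then $e\geq e_0/2$ on $[s_0,s_0+e_0]$, because $F$ is increasing and $\Phi'\leq\frac12$. Thus $e_0\leq(4P)^{1/3}$ in any case, and $p\leq\frac12+\frac12s_0+(4P)^{1/3}+\eta$.
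\end{proof}

\section{The proof}

We begin by showing that, in a bipartite graph, every vertex can keep almost half of its list.

\begin{lemma}\label{lem:bip}
Let $\Delta\geq3$, let $H$ be a bipartite graph with maximum degree at most $\Delta$, and let $L$ give exactly $K$ colours to each vertex. Set $\eta=(\ln(K\Delta))^{1/2}K^{-1/4}$. Then $H$ has a $(\frac12-10\eta^{1/3})K$-fold $L$-multicolouring.
\end{lemma}
\begin{proof}
We may assume that $H$ is connected and has an edge, and that $10\eta^{1/3}<\frac12$. In particular, $\eta<1$ and $K\geq3$. Set
\[
\beta=\eta\sqrt K=\frac{\ln(K\Delta)}{\eta},\qquad\gamma=\frac2{\eta K},\qquad\theta=\frac1{K\Delta},\qquad R=2\sqrt{\ln K}.
\]
As $\eta\geq K^{-1/4}$, each of $1/\beta$, $\gamma/2$, $1/K$, and $1/(K\eta)$ is at most $\eta$.

Let $V=V(H)$, let $\cC$ be the set of all colours, and let $\cT$ be the set of pairs $(uv,c)$ with $uv\in E(H)$ and $c\in L(u)\cap L(v)$. We introduce a real variable $y_{v,c}$ for each $v\in V$ and $c\in L(v)$, and write $y_v=(y_{v,c})_{c\in L(v)}\in\RR^K$. Define
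\[
w_{uvc}=\theta^4\exp\big(\beta(y_{u,c}+y_{v,c})\big)\quad\text{if }(uv,c)\in\cT,
\]
and $w_{uvc}=0$ otherwise. Let $W=W(y)$ be the symmetric $V\times V$ matrix with
\[
W_{vv}=P(y_v),\qquad W_{uv}=\theta+\sum_cw_{uvc}\quad\text{if }uv\in E(H),
\]
and all other entries zero. It is non-negative and irreducible. By the Perron--Frobenius theorem, its largest eigenvalue $\lambda(y)$ is simple and has a positive unit eigenvector. Moreover, $\lambda(y)$ is at least as large as every entry of $W(y)$. By Proposition~\ref{prop:P}, $\lambda(y)$ therefore attains a minimum.

From now on, we fix a minimiser $y$, with eigenvalue $\lambda$ and positive unit eigenvector $\psi$. Our aim is to show that $\lambda\leq29\eta$. The row sums of $W(0)$ give $\lambda\leq\frac12+\Delta(\theta+K\theta^4)\leq1$. It follows from $W\psi=\lambda\psi$ that
\begin{equation}\label{eq:harnack}
\psi(u)\leq\psi(v)/\theta\qquad\text{for all adjacent }u,v.
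\end{equation}
Put $m_{uvc}=\psi(u)\psi(v)w_{uvc}$. The derivative of $\lambda$ with respect to $y_{v,c}$ vanishes, so Lemma~\ref{lem:perturb} gives
\begin{equation}\label{eq:first}
\psi(v)^2\,\partial_cP(y_v)=-2\beta\sum_um_{uvc}.
\end{equation}
By Proposition~\ref{prop:P}(i) and (ii), for all $v\in V$ and $c\in L(v)$ we get
\begin{equation}\label{eq:load}
\sum_um_{uvc}\leq\frac{\psi(v)^2}{\beta K}\qquad\text{and}\qquad y_{v,c}\leq R.
\end{equation}

For $f\in\RR^V$, write $\hat f(v)=f(v)/\psi(v)$. Using $W\psi=\lambda\psi$ again, we have
\[
f\tp(\lambda I-W)f=\sum_{uv\in E(H)}W_{uv}\psi(u)\psi(v)\big(\hat f(u)-\hat f(v)\big)^2.
\]
Let $U$ be the span of the eigenvectors of $W$ with eigenvalue greater than $\lambda-\gamma$. By the last identity and~\eqref{eq:load}, every unit vector $f\in U$ satisfies
\begin{equation}\label{eq:energy}
\sum_{\cT}m_{uvc}\big(\hat f(u)-\hat f(v)\big)^2\leq\gamma
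\qquad\text{and}\qquad
\sum_{\cT}m_{uvc}\big(\hat f(u)^2+\hat f(v)^2\big)\leq\frac1\beta.
\end{equation}

\begin{claim}\label{cl:one}
Every unit vector $f\in U$ satisfies
\[
\sum_vf(v)^2P(y_v)\geq\lambda-4\eta\qquad\text{and}\qquad\sum_vf(v)^2\langle y_v,\nabla P(y_v)\rangle\leq14\eta.
\]
\end{claim}
\begin{proofclaim}
We have $f\tp Wf\geq\lambda-\gamma$. The off-diagonal entries contribute
\[
2\theta\sum_{uv\in E(H)}f(u)f(v)+2\sum_{\cT}m_{uvc}\hat f(u)\hat f(v)\leq\theta\Delta+\frac1\beta\leq2\eta
\]
to this quantity, so the first inequality holds. By~\eqref{eq:first}, the left-hand side of the second one equals
\[
-2\beta\sum_{\cT}m_{uvc}\big(\hat f(u)^2y_{u,c}+\hat f(v)^2y_{v,c}\big).
\]
We split this sum according to the sign of $z=y_{u,c}+y_{v,c}$.

If $z\geq0$, then $|y_{v,c}|\leq R$ by~\eqref{eq:load}, and so
\[
\hat f(u)^2y_{u,c}+\hat f(v)^2y_{v,c}=\hat f(u)^2z+\big(\hat f(v)^2-\hat f(u)^2\big)y_{v,c}\geq-R\,\big|\hat f(u)^2-\hat f(v)^2\big|.
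\]
By the Cauchy--Schwarz inequality and~\eqref{eq:energy}, these terms contribute at most $2\beta R\sqrt{2\gamma/\beta}=4RK^{-1/4}\leq8\eta$.

If $z<0$, then $-y_{v,c}\leq R+|z|$. Using~\eqref{eq:harnack} and $\beta\geq1$, we obtain
\[
-m_{uvc}\hat f(v)^2y_{v,c}\leq f(v)^2\,\theta^3\exp(-\beta|z|)\,(R+|z|)\leq f(v)^2\,\theta^3(R+1),
\]
and the same holds with $u$ and $v$ exchanged. Each vertex occurs in at most $1/\theta$ members of $\cT$. These terms thus contribute at most $2\beta(R+1)\theta^2\leq6/K\leq6\eta$.
\end{proofclaim}

Let $f_1,\dots,f_N$ be an orthonormal basis of $U$, and let $\rho(v)=\sum_kf_k(v)^2$. Note that $N\geq1$ and $\sum_v\rho(v)=N$.

\begin{claim}\label{cl:two}
We have $\sum_v\rho(v)\tr\nabla^2P(y_v)\geq-10\eta N$.
\end{claim}
\begin{proofclaim}
Let $\sigma_v=1$ on one side of $H$ and $\sigma_v=-1$ on the other. Consider the Euclidean space $U^{\cC}$, with $\|x\|^2=\sum_c\|x_c\|^2$. To each $x=(x_c)_{c\in\cC}$ in it, we associate the direction $h$ given by $h_{v,c}=\sigma_v\hat x_c(v)$. Let $W'$ and $W''$ be the first two derivatives of $W(y+sh)$ at $s=0$, and let $b=W'\psi$. Writing $x[v]=(x_c(v))_{c\in L(v)}$, we have
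\begin{equation}\label{eq:second}
\psi\tp W''\psi=\sum_vx[v]\tp\,\nabla^2P(y_v)\,x[v]+2\beta^2\sum_{\cT}m_{uvc}\big(\hat x_c(u)-\hat x_c(v)\big)^2.
\end{equation}
Moreover, by~\eqref{eq:first},
\begin{equation}\label{eq:b}
\begin{aligned}
\psi(v)b(v)&=\psi(v)^2\langle\nabla P(y_v),h_v\rangle+\beta\sum_{c,u}m_{uvc}(h_{u,c}+h_{v,c})\\
&=-\sigma_v\beta\sum_{c,u}m_{uvc}\big(\hat x_c(u)+\hat x_c(v)\big).
\end{aligned}
\end{equation}
Define a quadratic form on $U^{\cC}$ by
\[
Q(x)=\psi\tp W''\psi+\frac2\gamma\|b\|^2.
\]
If $b$ is orthogonal to $U$, then, by Lemma~\ref{lem:perturb}, $Q(x)$ is at least the second derivative of $\lambda(y+sh)$ at $s=0$. This derivative is non-negative, since $y$ is a minimiser. As $b$ depends linearly on $x$, the form $Q$ is thus non-negative on a subspace of codimension at most $N$, and so it has at most $N$ negative eigenvalues. By~\eqref{eq:second} and Proposition~\ref{prop:P}(iii), we also have $Q(x)\geq-\frac2{K\eta}\|x\|^2\geq-2\eta\|x\|^2$ for all $x$. Therefore
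\[
\tr Q\geq-2\eta N.
\]

On the other hand, $\tr Q=\EE Q(x)$, where $x_c=\sum_k\xi_{c,k}f_k$ and the $\xi_{c,k}$ are independent standard normal variables. The first sum in~\eqref{eq:second} has expectation $\sum_v\rho(v)\tr\nabla^2P(y_v)$. By~\eqref{eq:energy}, the second term has expectation at most $2\beta^2\gamma N=4\eta N$. By~\eqref{eq:b}, the Cauchy--Schwarz inequality, and~\eqref{eq:load},
\[
\EE\,b(v)^2=\frac{\beta^2}{\psi(v)^2}\sum_{k,c}\Big(\sum_um_{uvc}\big(\hat f_k(u)+\hat f_k(v)\big)\Big)^2
\leq\frac\beta K\sum_{k,c,u}m_{uvc}\big(\hat f_k(u)+\hat f_k(v)\big)^2.
\]
Summing over $v$ counts each member of $\cT$ twice, so~\eqref{eq:energy} gives $\EE\|b\|^2\leq4N/K$. Hence $\frac2\gamma\EE\|b\|^2\leq4\eta N$. Altogether,
\[
-2\eta N\leq\tr Q\leq\sum_v\rho(v)\tr\nabla^2P(y_v)+8\eta N.
\]
\end{proofclaim}

We now apply Proposition~\ref{prop:P}(iv) to each $y_v$, multiply by $\rho(v)$, and sum. Together with Claim~\ref{cl:one} for $f_1,\dots,f_N$ and Claim~\ref{cl:two}, this gives
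\[
(\lambda-4\eta)N\leq\sum_v\rho(v)P(y_v)\leq14\eta N+10\eta N+\eta N,
\]
that is, $\lambda\leq29\eta$.

Finally, let $S(v)=\{c\in L(v):y_{v,c}>2\eta\}$. For $(uv,c)\in\cT$ we have $w_{uvc}\leq\lambda\leq1$, so $y_{u,c}+y_{v,c}\leq4\ln(K\Delta)/\beta=4\eta$. Thus $S$ is an $L$-multicolouring. As $P(y_v)\leq\lambda\leq29\eta$ for every $v$, Proposition~\ref{prop:P}(v) shows that $|S(v)|\geq(\frac12-10\eta^{1/3})K$.
\end{proof}

To pass to general graphs, we give each colour a whole fractional colouring, and merge its independent sets two by two until only one is left.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
A \emph{$(j,k)$-system} is a family of independent sets $I_{c,i}$ of $G$, one for each colour $c$ and each $1\leq i\leq2^j$, such that $c\in L(v)$ whenever $v\in I_{c,i}$, and every vertex lies in $I_{c,i}$ for at least $k$ pairs $(c,i)$. A $(0,k)$-system is the same thing as a $k$-fold $L$-multicolouring.

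We first show that, if $j\geq1$ and $x=k/\ln^2\Delta$ exceeds a suitable absolute constant, then
\begin{equation}\label{eq:halving}
\text{a $(j,k)$-system yields a $\big(j-1,\,(1-x^{-1/30})k/2\big)$-system.}
\end{equation}
For each pair $p=(c,i)$ with $1\leq i\leq2^{j-1}$, write $A_p=I_{c,2i-1}$ and $B_p=I_{c,2i}$. For each vertex $v$, choose sets $\mathcal A(v)\subseteq\{p:v\in A_p\}$ and $\mathcal B(v)\subseteq\{p:v\in B_p\}$ whose sizes add up to $\lceil k\rceil$. Let $q=\lceil k/\sqrt x\,\rceil$. Cut each of $\mathcal A(v)$ and $\mathcal B(v)$ into \emph{blocks} of size $q$, discarding fewer than $q$ elements from each. We call these the $A$-blocks and the $B$-blocks of $v$.

Let $H$ be the bipartite graph with one vertex for each block of each vertex of $G$, in which an $A$-block of $u$ is adjacent to a $B$-block of $v$ whenever $u=v$ or $uv\in E(G)$. Its maximum degree is at most $k(\Delta+1)$. The list of a block is the set of its $q$ elements. We have $q\geq\sqrt x\ln^2\Delta$ and $\ln(qk(\Delta+1))=O(\ln x\cdot\ln\Delta)$. So Lemma~\ref{lem:bip} provides a $(\frac12-\epsilon)q$-fold multicolouring $S$ of $H$, with $\epsilon=O\big((\ln^2x/\sqrt x)^{1/12}\big)$.

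Let $I'_p$ be the set of vertices $v$ having a block $\mathfrak b$ with $p\in S(\mathfrak b)$. Then $I'_p\subseteq A_p\cup B_p$. Two adjacent vertices cannot enter $I'_p$ through blocks of the same type, as $A_p$ and $B_p$ are independent. They cannot enter it through blocks of different types either, as such blocks are adjacent in $H$. So $I'_p$ is independent. For a fixed vertex $v$, the sets $S(\mathfrak b)$ of its blocks are pairwise disjoint, because two of its blocks are either disjoint or adjacent in $H$. Hence $v$ lies in $I'_p$ for at least $(k-2q)(\frac12-\epsilon)$ pairs $p$. For large $x$ this is at least $(1-x^{-1/30})k/2$, which proves~\eqref{eq:halving}.

Now take a multiset of independent sets witnessing $\chi_f(G)\leq r$, and add empty sets until its size is the next power of two, say $2^m$. Every vertex lies in at least $2^{m-1}/r$ of its members. Intersecting them with $\{v:c\in L(v)\}$, for each colour $c$, gives an $(m,2^{m-1}K/r)$-system. Let $\epsilon_i=(2^{i-2}C_0)^{-1/30}$, and take $C_0$ so large that $\sum_{i\geq1}\epsilon_i\leq\frac12$ and that~\eqref{eq:halving} holds for all $x\geq C_0/2$. For $0\leq j\leq m$, set
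\[
k_j=\frac{2^{j-1}K}{r}\prod_{i=j+1}^m(1-\epsilon_i)\geq\frac{2^{j-2}K}{r}\geq2^{j-2}C_0\ln^2\Delta.
\]
By~\eqref{eq:halving} and downward induction, there is a $(j,k_j)$-system for every $j$. The case $j=0$ is the desired statement.
\end{proof}

We turn to the structure of graphs with small dichoosability. An \emph{$(a,M)$-pair} in a graph consists of two disjoint vertex sets $X\neq\emptyset$ and $Y$ such that $|Y|\geq M|X|$ and every vertex of $Y$ has at least $a$ neighbours in $X$.

\begin{lemma}\label{lem:pair}
Let $t\geq2$ and $d\geq1$ be integers, and set $a=8dt^2$ and $M=(4dt)^{3t}$. If $G$ contains an $(a,M)$-pair, then $\dicho(G)>t$ and $\cho^d(G)>t$.
\end{lemma}
\begin{proof}
Both parameters are monotone under taking subgraphs. So we may assume that $G$ is bipartite with sides $X$ and $Y$, that $|Y|=M|X|$, and that every vertex of $Y$ has degree exactly $a$.

Let $B_1,\dots,B_t$ be disjoint sets of $t$ colours each. Give each vertex of $X$ one of these sets as its list, uniformly and independently at random. Call $y\in Y$ \emph{saturated} if, for every $i$, more than $dt$ neighbours of $y$ have list $B_i$. The expected number of such neighbours is $8dt$, so by Lemma~\ref{lem:chernoff} the vertex $y$ is saturated with probability at least $1-t\exp(-3t)\geq\frac12$. We fix the lists on $X$ so that at least half of $Y$ is saturated.

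Let $G^\star$ be the graph on $X$ in which two vertices are adjacent if they have a common neighbour in $Y$. Its average degree is at most $a^2M$. A \emph{state} is a pair $(\phi,O)$, where $\phi$ is a colouring of $X$ from its lists and $O$ is an acyclic orientation of $G^\star$. Since $t\leq a\leq M^{1/3}$, Lemma~\ref{lem:acyclic} shows that there are at most $(t(a^2M+1))^{|X|}\leq M^{3|X|}$ states.

Consider a state $(\phi,O)$ and a saturated vertex $y$. For each $i$, by the pigeonhole principle, we can fix a colour $c_i\in B_i$ that $\phi$ uses on more than $d$ neighbours of $y$. We also fix two of these neighbours, $x_i$ and $x_i'$, named so that $x_ix_i'$ is an arc of $O$.

Now give each vertex of $Y$ a list consisting of one uniformly random colour from each $B_i$, and let $D$ be a uniformly random orientation of $G$, all choices being independent. Say that $y$ \emph{blocks} the state if $L(y)=\{c_1,\dots,c_t\}$ and $D$ contains the arcs $x_i'y$ and $yx_i$ for every $i$. This has probability $(4t)^{-t}\geq M^{-1/3}$, independently for distinct saturated vertices. The probability that some state is not blocked is thus at most
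\[
M^{3|X|}\exp\big(-\tfrac12M^{2/3}|X|\big)<1,
\]
where we use that $M\geq2^{18}$. We fix $L$ and $D$ so that every state is blocked.

Let $\phi$ be any $L$-colouring of $G$. For every acyclic orientation $O$ of $G^\star$, some vertex $y$ blocks $(\phi|_X,O)$, and $\phi(y)=c_i$ for some $i$. In particular, $y$ has more than $d$ neighbours of its own colour, so $\phi$ is not $d$-improper. Suppose that $\phi$ is a dicolouring of $D$. Then $V(G)$ has a linear order in which all monochromatic arcs of $D$ go forward. Let $O$ be the orientation of $G^\star$ given by this order. For the corresponding $y$ and $i$, the directed path $x_i'yx_i$ is monochromatic, so $x_i'$ precedes $x_i$. This contradicts the fact that $x_ix_i'$ is an arc of $O$.
\end{proof}

The next lemma arranges the vertices in levels. Raising the vertices one step at a time is in the spirit of Lipschitz percolation~\cite{lipschitz}.

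\begin{lemma}\label{lem:levels}
Let $a,M\geq2$ be integers, let $\Delta=2^{10}aM^3$, and let $G$ be a graph with no $(a,M)$-pair. Then there is a function $h\colon V(G)\to\mathbb N$ such that every vertex $v$ has
\begin{enumerate}[label=(\roman*)]
\item fewer than $a$ neighbours $u$ with $h(u)\geq h(v)+2$, and
\item at most $\Delta$ neighbours $u$ with $h(u)\geq h(v)-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that some subgraph of $G$ has minimum degree at least $16aM$. Put each of its vertices in $X$ independently with probability $\frac1{4M}$, and let $Y$ consist of its other vertices that have at least $a$ neighbours in $X$. By Lemma~\ref{lem:chernoff}, each vertex of the subgraph lies in $Y$ with probability at least $1-\frac18-\frac14>\frac14$. So $\EE(|Y|-M|X|)>0$, and some outcome is an $(a,M)$-pair, a contradiction. Hence every set $Z\subseteq V(G)$ spans at most $16aM|Z|$ edges.

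Start with $h=0$. As long as some vertex $v$ violates (i) or (ii), increase $h(v)$ by one. We only have to show that this process stops. At any given time, let $V_i=\{v:h(v)\geq i\}$ for $i\geq-1$; these sets only grow. If $i\geq0$ and $v\in V_{i+1}$, then $h(v)$ was raised from $i$ to $i+1$ at some point. So $v$ has at least $a$ neighbours in $V_{i+2}$, or more than $\Delta$ neighbours in $V_{i-1}$. Using the absence of $(a,M)$-pairs in the first case, and the edge count above in the second, we get
\[
|V_{i+1}|\leq(M+1)|V_{i+2}|+\frac{32aM}{\Delta}|V_{i-1}|.
\]
Let $n_i=(4M)^i|V_i|$. Only finitely many of these numbers are non-zero, and for $i\geq0$,
\[
n_{i+1}\leq\frac{M+1}{4M}\,n_{i+2}+\frac{512aM^3}{\Delta}\,n_{i-1}\leq\frac38\,n_{i+2}+\frac12\,n_{i-1}.
\]
The largest of them is therefore $n_0=|V(G)|$. Thus $(4M)^{h(v)}\leq|V(G)|$ for every $v$ at all times, and the process stops.
\end{proof}

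We can now prove the two main theorems.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a=8t^2$ and $M=(4t)^{3t}$. By Lemma~\ref{lem:pair} with $d=1$, the graph $G$ has no $(a,M)$-pair. Let $h$ and $\Delta$ be given by Lemma~\ref{lem:levels}, so that $\ln\Delta=O(t\ln t)$. Let $G'$ be the spanning subgraph of $G$ formed by the edges $uv$ with $|h(u)-h(v)|\leq1$. It has maximum degree at most $\Delta$.

Let $r=\chi_f(G)$ and $K=\lceil r\max(4a,C_0\ln^2\Delta)\rceil=O(rt^2\ln^2t)$, and let $L$ be a $K$-list assignment of $G$. By Theorem~\ref{thm:round}, $G'$ has an $a$-fold $L$-multicolouring $S$. Colour the vertices in order of non-increasing $h$, giving each $v$ a colour of $S(v)$ that is not used on any neighbour $u$ with $h(u)\geq h(v)+2$. This is possible, as there are fewer than $a$ such neighbours. The ends of an edge of $G'$ receive distinct colours because $S$ is a multicolouring, and the ends of any other edge do so by construction. Hence $\cho(G)\leq K$.
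\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:improper}]
Let $t=\max(\cho^d(G),2)\leq\cho(G)$. It suffices to show that $\cho(G)=O(t^2\ln^2t)$, where the implicit constants may depend on $d$. With $a=8dt^2$ and $M=(4dt)^{3t}$, Lemma~\ref{lem:pair} shows that $G$ has no $(a,M)$-pair. Define $h$, $\Delta$, and $G'$ as in the previous proof. Again, $\ln\Delta=O(t\ln t)$.

Let $G^+$ be the graph on $V(G)\times\{1,\dots,4d\}$ in which $(u,i)$ and $(v,j)$ are adjacent if $i\neq j$ and either $u=v$ or $uv\in E(G')$. It is $4d$-colourable and has maximum degree at most $4d(\Delta+1)$. Given a $K$-list assignment $L$ of $G$, give the list $L(v)$ to each $(v,i)$. By Theorem~\ref{thm:round}, some $K=O(t^2\ln^2t)$ guarantees that $G^+$ has an $(a+t)$-fold multicolouring $S$ from these lists.

We colour the levels $Z_\ell=h^{-1}(\ell)$ in decreasing order of $\ell$. Let $J_\ell=\{1,\dots,2d\}$ if $\ell$ is even, and $J_\ell=\{2d+1,\dots,4d\}$ otherwise. For $v\in Z_\ell$ and $i\in J_\ell$, delete from $S(v,i)$ the colours used on the neighbours of $v$ of level at least $\ell+2$. At least $t$ colours remain. So, for each $i\in J_\ell$, the graph $G[Z_\ell]$ has a $d$-improper colouring $\phi_i$ from the reduced lists with index $i$.

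Consider the graph on $Z_\ell\times J_\ell$ in which $(u,i)$ and $(v,i)$ are adjacent whenever $uv\in E(G)$ and $\phi_i(u)=\phi_i(v)$. It has maximum degree at most $d$. By Lemma~\ref{lem:haxell}, it has an independent set of the form $\{(v,i(v)):v\in Z_\ell\}$. We give each $v\in Z_\ell$ the colour $\phi_{i(v)}(v)$.

Let $uv$ be an edge of $G$. If $uv\notin E(G')$, its ends get distinct colours thanks to the deletions. If $uv\in E(G')$ and $i(u)\neq i(v)$, they do because $S$ is a multicolouring of $G^+$. Otherwise $u$ and $v$ lie on the same level, and they get distinct colours by the choice of the independent set. Hence $\cho(G)\leq K$.
\end{proof}

\end{document}
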